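# Universal dispersion relations of generic smooth periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the operator $-\rho^{-1}\Delta$ in the plane, with $\rho$ smooth, positive and periodic. We give an open condition, involving one closed ray, under which a $C^\infty$-generic $\rho$ is universal: after an affine change of energy, the dispersion relation of every real periodic graph is approximated by an isolated group of its bands. Such a medium has infinitely many spectral gaps, and the quasimomenta of its gap edges are dense in the Brillouin zone. The condition holds on a uniformly dense set of coefficients. Thus the Bethe–Sommerfeld property fails generically in open sets of smooth media of arbitrarily low contrast.

## 1. Introduction

Let $\rho$ be a smooth, positive, $\mathbb Z^2$-periodic function. The operator
$$H_\rho=-\rho^{-1}\Delta\quad\text{on }L^2=L^2(\mathbb R^2,\rho\,dx)$$
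describes sound in a periodic medium and the TM modes of a planar photonic crystal. It is also the Laplacian of the metric $\rho|dx|^2$. Its Floquet–Bloch fibers have eigenvalues $\lambda_1(\alpha)\le\lambda_2(\alpha)\le\cdots$, indexed by $\alpha\in\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$. Two basic questions are how many gaps separate the ranges of these functions, and where in $\mathbb T^2$ the gap edges are attained.

The second question is best understood on periodic graphs. Edges need not lie at symmetry points [HKSW]. However, Berkolaiko, Canzani, Cox and Marzuola [BCCM] proved that on a real $\mathbb Z^2$-periodic graph with one crossing edge per generator, local extrema of simple branches are global, under a non-vanishing condition on the eigenvector.

For the first question, the Bethe–Sommerfeld conjecture predicts finitely many gaps. This is a theorem for smooth lower order perturbations of $-\Delta$ [Pa, PS]. For photonic crystals it was conjectured in [Ku] and proved for separable $\rho$ in [Vo]. Any finite number of gaps can occur on periodic manifolds [Po]. Ammari, Gao and Qiu [AGQ] obtained infinitely many gaps for $L^1$-generic bounded measurable coefficients in divergence form, and conjectured that continuity restores finiteness.

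We show that all the behavior possible on graphs occurs inside a single smooth medium, and that in a large open set this is the *generic* situation.

A *real graph symbol* is a Hermitian $N\times N$ trigonometric polynomial $T(\alpha)$ with $T(-\alpha)=\overline{T(\alpha)}$. These are the Floquet–Bloch transforms of real symmetric operators on $\mathbb Z^2$-periodic graphs.

**Definition 1.1.** The coefficient $\rho$ is *universal* if for every real graph symbol $T$ and every $\varepsilon>0$ there are $n\ge1$, $s>0$ and $\lambda^\circ>1/\varepsilon$ such that, for all $\alpha$,
$$\left|\frac{\lambda_{n+j}(\alpha)-\lambda^\circ}{s}-\lambda_j\big(T(\alpha)\big)\right|<\varepsilon\quad(1\le j\le N),$$
$$\lambda_n(\alpha)<\lambda^\circ-s/\varepsilon,\qquad \lambda_{n+N+1}(\alpha)>\lambda^\circ+s/\varepsilon .$$

Our hypothesis concerns *rays*, that is, complete geodesics of $\rho|dx|^2$ in $\mathbb R^2$. Put $Q=[-2,3]^2$.

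**Definition 1.2.** A primitive closed ray $\gamma$ meeting $(0,1)^2$ is *blocking* if:

1. it is elliptic, meaning that its linearized return map has non-real eigenvalues;
2. every ray that meets $Q$, including $\gamma$ itself, crosses $\gamma$ transversally somewhere;
3. some closed arc of $\gamma$ has two conjugate points in its interior and contains no multiple point of the projection of $\gamma$ to $\mathbb R^2/\mathbb Z^2$.

Let $\mathcal U$ be the set of coefficients with a blocking ray. It is $C^2$-open, because elliptic closed rays and transversal crossings persist and $Q$ is compact.

**Theorem 1.3.** *In the $C^\infty$ topology, the universal coefficients in $\mathcal U$ form a dense $G_\delta$ subset of $\mathcal U$.*

**Theorem 1.4.** *Every smooth positive periodic function is a uniform limit of elements of $\mathcal U$.*

**Corollary 1.5.** *For generic $\rho\in\mathcal U$ the following hold.*

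1. *$H_\rho$ has infinitely many gaps.*
2. *For every $\alpha^\circ$ and every neighborhood of $\{\pm\alpha^\circ\}$, infinitely many gap edges are attained only in that neighborhood.*
3. *There are isolated bands with arbitrarily many different local minimum values.*

Thus the Bethe–Sommerfeld conjecture for $H_\rho$ cannot be saved by assuming both smoothness and Baire genericity. Nor can the edges of such a medium be found by checking symmetry lines, or by stopping a search at the first local extremum.

Some comments on the statements are in order. The reality of $T$ reflects the identity $\lambda_n(-\alpha)=\lambda_n(\alpha)$. We make no claim about genericity in the sense of measure, or about analytic coefficients. Dimension two is essential to the proof, which needs rays to intersect. Finally, in periodic coordinates with constant volume density, $H_\rho$ has divergence form with smooth coefficients. Hence the results also apply to the planar conjecture of [AGQ].

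### Ideas of the proof and outline of the paper

By Baire's theorem, it suffices to produce one prescribed group of bands at one high energy $h^{-2}$.

In Section 2 we create a tube of closed rays near $\gamma$, using a theorem of Gelfreich, Gonchenko, Shilnikov and Turaev on area-preserving maps. Our term "universal" is modeled on theirs. In Section 3 we tune the tube so that it carries at least $c_0/h$ quasimodes of one energy, as in the clusters of [We].

The difficulty is that $c_0$ is uncontrollably small, while the number of channels between cells is a fixed multiple of $1/h$. Section 4 overcomes this by showing that a nonlocal perturbation of rank $\nu/h$ per cell opens a gap, for *any* $\nu>0$. We cut almost all rays into long segments by mirrors, and remove the few remaining states by a topological argument (Appendix A).

In Section 5 we imitate this perturbation by a tiny change of $\rho$, acting resonantly through the quasimodes. Resonant gap opening goes back to [SA], and the prescription of a splitting eigenvalue to [CdV]. As in [BCCM], eigenvalues are counted through the inertia of Schur complements. Section 6 constructs blocking rays.

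## 2. A tube of closed rays

We write $p=|\xi|^2/\rho(x)-1$, $\Sigma=\{p=0\}$ and $\iota(x,\xi)=(x,-\xi)$. The Hamiltonian flow of $p$ is $\varphi_t$, and $\Sigma/\mathbb Z^2$ carries the Liouville measure.

### 2.1. Prescribing the return map

Fix $\rho_*\in\mathcal U$ and a blocking ray $\gamma$. In Fermi coordinates along the arc of Definition 1.2(3), the metric is $dy^2+j(t,y)^2dt^2$ with $0\le t\le t_1$. Take a strip around the arc that embeds in the torus and meets $\gamma$ only along the arc.

Let $a$ be small, supported in a fixed compact subset of the open strip, and extended periodically. Let $\Psi_a(y,\eta)$ be the return map to $t=0$ for the coefficient $(1+a)\rho_*$. The next lemma is in the spirit of Guillemin's construction of Zoll metrics [Gu].

**Lemma 2.1.** *There is a closed disc $D$ centered at $0$ with the following properties.*

1. *Every area-preserving map sufficiently $C^\infty$-close to $\Psi_0$ near $3D$ agrees on $D$ with some $\Psi_a$. Moreover, $a\to0$ in $C^\infty$ as the map tends to $\Psi_0$.*
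2. *For small $a$ there is a continuous linear map $f\mapsto b$, from $C^\infty(D)$ to smooth functions supported in the strip, such that the ray starting at $z\in D$ has $\int b\,ds=f(z)$ over its passage through the strip.*

*Proof.* Rays near $\gamma$, parametrized by $t$, solve Hamilton's equations for $-j(1+a-\eta^2)^{1/2}$. The map $\Psi_0^{-1}\Psi_a:(y,\eta)\mapsto(y',\eta')$ has a generating function $y\eta'+\Theta_a(w)$, where $w=(y,\eta')$. Modulo constants, the derivative of $a\mapsto\Theta_a$ is
$$(I_ab)(w)=\int b\big(t,Y(t,w)\big)\,m(t,w)\,dt .$$
Here $y=Y(t,w)$ is the ray labeled by $w$, and $m\,dt$ is a nonzero constant times $ds/(1+a)$. The functions $\Theta_a,Y,m$ are smooth tame functions of $a$ in the sense of [Ha].

By the Nash–Moser theorem [Ha, Part III, Theorem 1.1.3], a smooth tame map whose derivative has a smooth tame family of right inverses has a continuous local right inverse. Both assertions therefore follow once we construct such a family for $I_a$ on $2D$.

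For $f$ supported in $3D$ put
$$(S_af)(t,y)=\chi(t)\chi_1(y)\iint e^{i\sigma(y-Y(t,w'))}|\sigma|f(w')\,dw'd\sigma ,$$
where the cutoff $\chi_1$ equals $1$ on the rays in question. Write $Y(t,w)-Y(t,w')=(w-w')\cdot\Omega(t,w,w')$. For $a=0$ and $w=w'=0$, the components of $\Omega$ are a fundamental pair of Jacobi fields. Hence $\Omega\wedge\partial_t\Omega\neq0$, and $\Omega$ takes every projective direction between the conjugate points.

The substitution $\xi=\sigma\Omega$ gives
$$I_aS_af(w)=(2\pi)^{-2}\iint e^{i(w-w')\cdot\xi}\,\beta_a(w,w',\xi)f(w')\,dw'd\xi,
\qquad
\beta_a=(2\pi)^2\sum_{t:\ \Omega\parallel\xi}\frac{\chi\, m}{|\Omega\wedge\partial_t\Omega|}.$$
The symbol $\beta_a$ is homogeneous of degree zero in $\xi$, smooth for $\xi\ne0$, and smooth tame in $a$. Take $\chi\ge0$ positive on the closed interval between the conjugate points. Then $\beta_0(0,0,\cdot)$ does not vanish. Dividing $\chi(t)$ by $\beta_0(0,0,\Omega(t,0,0))$, we make it identically $1$.

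Let $\phi$ be a cutoff equal to $1$ on $2D$ and supported in $3D$, and put $L_a=\phi(I_aS_a-1)\phi$. The $L^2$ norm of an operator of this form is bounded by a fixed $C^k$ norm of its symbol on $|\xi|=1$. Rescaling $D$ to unit size, we see that $\|L_a\|\le1/2$ if first $D$ and then $a$ are small.

Commuting a derivative through $L_a$ applies $\partial_w+\partial_{w'}$ to the symbol. Thus, for some fixed $d$,
$$\|L_af\|_{H^s}\le\tfrac12\|f\|_{H^s}+C_s\sum_{i<s}\big(1+\|a\|_{C^{s-i+d}}\big)\|f\|_{H^i}.$$
Induction and interpolation show that $(1+L_a)^{-1}$ is tame. As the inverse of a smooth tame family, it is then smooth tame. The required right inverse is $S_a\phi(1+L_a)^{-1}$, composed with an extension operator from $2D$. ∎

### 2.2. The tube

We use the following result from dynamics.

**Theorem 2.2** ([GT], [GTS]). *Let a smooth area-preserving map of a surface have an elliptic fixed point, and fix a neighborhood of that point. An arbitrarily $C^\infty$-small area-preserving perturbation has an open disc whose iterates stay in this neighborhood and on which some iterate is the identity.*

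In more detail, [GT] creates a homoclinic tangency near the fixed point. From it, [GTS] produces elliptic periodic orbits whose Birkhoff coefficients vanish to any given order. One then cuts off the remainder of the normal form and makes the rotation angle rational.

**Proposition 2.3.** *Arbitrarily $C^\infty$-close to $\rho_*$ there is a coefficient $\rho$ with an open disc $\mathcal D\subset\Sigma$, transversal to the flow, such that:*

1. *The orbits through $\overline{\mathcal D}$ are closed, with a common minimal period $t_0$, and meet $\overline{\mathcal D}$ once per period. If $\mathcal T$ is their union, the sets $\mathcal T+m$ and $\iota\mathcal T+m$, $m\in\mathbb Z^2$, are pairwise disjoint.*
2. *Each ray of $\mathcal T$ is within Hausdorff distance $1/10$ of $\gamma$, and is crossed transversally by every ray that meets $Q$.*
3. *Each $f\in C_c^\infty(\mathcal D)$ equals $\int_0^{t_0}b\circ\varphi_t\,dt$ for a smooth periodic function $b(x)$ depending linearly and continuously on $f$.*
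4. *The periodic orbits in $\Sigma/\mathbb Z^2$ outside $\mathcal T\cup\iota\mathcal T$ have measure zero.*

*Proof.* Choose a closed periodic neighborhood $\Gamma$ of $\gamma+\mathbb Z^2$. We take it so thin that, for small $a$, any ray staying in $\Gamma$ follows a translate of $\gamma$ and, suitably oriented, meets the section only in $D$.

Apply Theorem 2.2 to $\Psi_0$, in a neighborhood so small that the resulting rays stay inside $\Gamma$ and are $C^1$-close to $\gamma$. Shrink the disc of periodic points so that the iterates of its closure are disjoint until they return. Lemma 2.1 now gives (1) and, on extending $f$ by zero to the other iterates, (3). Property (2) follows from Definition 1.2(2) by compactness.

To obtain (4) we insert two random perturbations $\sum_j s_j\phi_j$.

- Before applying Lemma 2.1, add such a series to the generating function. Here the $\phi_j$ are dense among test functions supported away from the labels of the iterates of $\overline{\mathcal D}$.
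- Afterwards, add such a series to the coefficient. Here the $\phi_j$ are dense among periodic test functions supported off $\Gamma$.

The $s_j$ are independent and uniform on intervals so short that the sums are $C^\infty$-small. Properties (1)–(3) persist.

In either case, consider a periodic orbit that meets the perturbed region. A suitable bump at a point visited once per period displaces the point of first return to first order. Hence so does some $\phi_j$. Near the given initial point, parameters and minimal period, the closing condition therefore has at most one solution in $s_j$.

Countably many such neighborhoods suffice. By Fubini's theorem these orbits almost surely have measure zero. The first perturbation handles closed rays inside $\Gamma$, and the second handles all others. ∎

This $\rho$ is fixed in Sections 3–5.

## 3. Basic semiclassical definitions and the quasimodes

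### 3.1. Basic definitions

We use the standard calculus of semiclassical pseudodifferential and Fourier integral operators [Zw, GS]. *Tempered* means $O(h^{-C})$ for some $C$, and *negligible* means $O(h^\infty)$. Microlocal statements about families of functions are uniform over the family. Put
$$A=h^2H_\rho-1+hb,$$
where $b=b_h(x)$ is real, periodic and bounded in $C^\infty$.

Near a disc in $\Sigma$ transversal to the flow there are symplectic coordinates $(t,y,\tau,\eta)$ in which $p=\tau$ and the disc lies in $t=\tau=0$. They are quantized by a microlocally unitary Fourier integral operator $\mathcal F$ with
$$A\mathcal F=\mathcal F\,hD_t\quad\text{microlocally}.\tag{3.1}$$
See [Zw, Chapter 12] and [SZ]. Unitarity is arranged by multiplying by $(\mathcal F^*\mathcal F)^{-1/2}$, which commutes with $hD_t$.

Transport by $e^{-itA/h}$ extends $\mathcal F$ to any bounded interval of $t$. It remains microlocally unitary on embedded flow boxes. The complex conjugate $\overline{\mathcal F}$ describes the reversed box, with $-hD_t$ in place of $hD_t$.

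Let $B'$ be a compact subset of an open subset $B$ of the disc. Take $q\in C_c^\infty(B;[0,1])$ equal to $1$ near $B'$. A *transversal basis* for $B'\subset B$ is an orthonormal eigenbasis $e_1,\dots,e_n\in L^2(\mathbb R_y)$ for the part of the spectrum of $\operatorname{Op}^w(q)$ in $[1/2,\infty)$.

By the functional calculus, the span of the $e_j$ is microlocalized in $\operatorname{supp}q$, and the projection onto it is microlocally the identity near $B'$. Comparing Hilbert–Schmidt norms gives, for small $h$ and an absolute constant $C$,
$$C^{-1}|B'|/h\le n\le C|B|/h.\tag{3.2}$$

### 3.2. The quasimodes of the tube

Fix $\psi\in C_c^\infty(\mathbb R)$ with $\psi\ge0$ and $\sum_j\psi(t+jt_0)=1$. Let $\mathcal D'\subset\mathcal D$ be compact, with $|\mathcal D'|\ge|\mathcal D|/2$.

**Lemma 3.1.** *One can choose $b$ so that there is a linear map $e\mapsto z_e$, defined on the span of a transversal basis for $\mathcal D'\subset\mathcal D$, with*
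$$Az_e=O(h^\infty),\qquad z_e=\mathcal F(\psi\otimes e)+O(h),\qquad\|z_e\|^2=t_0+O(h)$$
*for $\|e\|=1$. The functions $z_e$ are microlocalized in $\mathcal T$ and supported within $1/5$ of $\gamma$.*

*Proof.* The microlocal solutions of $Az=0$ near $\mathcal D$ are the functions $\mathcal F(1\otimes e)$. Continued once around the tube, such a solution returns as $\mathcal F(1\otimes Me)$. The monodromy $M$ is microlocally unitary and quantizes the return map [SZ].

The return map is the identity, so $M$ is pseudodifferential on $\mathcal D$, with principal symbol $e^{i\vartheta}$. After reducing an $h$-dependent constant modulo $2\pi$, the real function $\vartheta$ is locally bounded in $C^\infty$.

By the transport equation in the coordinates (3.1), adding $h^jb_j$ to $A$ multiplies the symbol of $M$ by
$$\exp\Big(-ih^{j-1}\int_0^{t_0}b_j\circ\varphi_t\,dt\Big)+O(h^j).$$
Proposition 2.3(3) lets us choose $b_1$ so that $M=1+O(h)$ near $\operatorname{supp}q$. If $j\ge2$ and $M=1+O(h^{j-1})$ there, unitarity makes the leading error imaginary, and a real $b_j$ removes it. Borel summation gives $M=1+O(h^\infty)$ near $\operatorname{supp}q$.

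The local solutions now agree on overlaps. Patch them with a microlocal partition of unity whose symbols on $\Sigma$ depend only on $t$. This gives $z_e$, and the stated expansions follow from the symbol calculus in the coordinates (3.1). ∎

Choose a real orthonormal basis of the span of all $z_e$ and $\overline{z_e}$. Its translates define a real periodic operator $Z:\ell^2(\mathbb Z^2;\mathbb C^{n_Z})\to L^2$. Proposition 2.3(1) and (3.2) give
$$Z^*Z=1+O(h^\infty),\qquad AZ=O(h^\infty),\qquad n_Z\ge c_0/h,\tag{3.3}$$
with $c_0>0$ independent of $\mathcal D'$. We put $\Pi=ZZ^*$.

## 4. Opening a gap by a perturbation of small rank

Deform the unit square by less than $1/5$ into a fundamental domain $F$ whose piecewise smooth boundary contains no arc of a ray. By compactness there is an open set $O\Subset\operatorname{int}F$ such that every orbit segment of duration $1$ passes over $O+\mathbb Z^2$. All Floquet–Bloch fibers will act in $L^2(F)$.

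A *periodic matrix* is a real, translation invariant, finite range operator between spaces $\ell^2(\mathbb Z^2;\mathbb C^n)$. We call $n$ its size. A *bordered operator of size $n$* has the form
$$\mathbb A=\begin{pmatrix}A+h\Pi&U\\U^*&B\end{pmatrix}\quad\text{on }L^2\oplus\ell^2(\mathbb Z^2;\mathbb C^n).$$
Here the columns of $U$ are the translates of $n$ real functions in $L^2(F)$, and $B$ is a symmetric nearest neighbor periodic matrix. Both are tempered.

**Proposition 4.1.** *For every $\nu>0$ one can choose $\mathcal D'$ so that, for all small $h$, some bordered operator of size at most $\nu/h$ has a tempered inverse.*

The proof uses a large parameter $\ell\ge\max(10,t_0)$ and small parameters $c$ and $\mu$. They are chosen in this order, and then $h\to0$. In this section, constants $C$ and the constants in $O(1)$, $O(c)$, $O(\ell c)$ and $O(\ell^2c)$ do not depend on these parameters. Terms that vanish as $h\to0$ may depend on them.

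### 4.1. Mirrors

We start with a version of Rokhlin's lemma that respects time reversal.

**Lemma 4.2.** *There are finitely many flow boxes $\{\varphi_t(z):z\in\overline{B_i},\ 0\le t\le\ell_i\}$, with $B_i$ open in a transversal disc and $\ell/2\le\ell_i\le3\ell$, such that:*

1. *each end of each box lies over a single translate of $O$;*
2. *in $\Sigma/\mathbb Z^2$ the boxes are embedded, and the boxes, $\mathcal T$ and all their images under $\iota$ are pairwise disjoint;*
3. *these sets cover all but measure $\mu$.*

*Proof.* Work in the complement of $\mathcal T\cup\iota\mathcal T$, where almost every point is aperiodic. No orbit contains both $z$ and $\iota z$, since their midpoint would be fixed by $\iota$. We can therefore choose countably many small transversal discs $S_j$ over $O$ with two properties:

- visits to $S_j\cup\iota S_j$ are more than $\ell$ apart;
- each aperiodic point over $O$ is within time $1$ of some $S_j$.

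Inductively, mark the points of $S_j\cup\iota S_j$ that are not within time $\ell$ of an earlier mark. The marked set is Borel and $\iota$-invariant. On aperiodic orbits, consecutive marks are between $\ell$ and $2\ell+3$ apart. The involution $\iota$ pairs the segments between marks. Select one from each pair measurably.

After discarding a set of small measure, sort the selected segments into finitely many classes. In each class they start on one disc, end over one translate of $O$, and have nearly equal durations. Pass to compact sets of initial points, and trim both ends slightly to obtain a common duration. This gives disjoint compact boxes, with arbitrarily small loss of measure. Let $B_i$ be small neighborhoods of their bases. ∎

Disjointness implies $\sum|B_i|\le C/\ell$. Choose compact sets $B_i'\subset B_i$ and $\mathcal D'\subset\mathcal D$. Also choose bump functions $\chi_i^0,\chi_i^1\ge0$ in $C_c^\infty(0,\ell_i)$, supported close to $0$ and $\ell_i$ respectively.

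The *core* of a box is its part over $B_i'$ between the two bumps. The core of $\mathcal T$ is its part over $\mathcal D'$ with $0<t<t_0$. We arrange that the interiors of the cores and their reversals miss at most measure $2\mu$.

Let $X$ be a self-adjoint quantization of a periodic symbol with values in $[0,1]$. The symbol is supported in these interiors, thickened slightly in $\tau$. It equals $1$ on $\Sigma/\mathbb Z^2$ outside a set of measure $3\mu$.

Let $e_{ij}$ be a transversal basis for $B_i'\subset B_i$. Define $W\subset C_c^\infty(O)$ as the complex span of the functions
$$\operatorname{Re}\mathcal F_i(\chi_i^0\otimes e_{ij}),\qquad\operatorname{Im}\mathcal F_i(\chi_i^1\otimes e_{ij}),$$
translated into $O$ and cut off with negligible error. By (3.2),
$$\dim W\le C/(\ell h).\tag{4.1}$$

Orthogonality to $W$ places a mirror at each end of each box. Let $\mathsf A_\alpha$ be the compression of $(A(\alpha)+h\Pi(\alpha))/(ch)$ to $W^\perp\subset L^2(F)$. Let $R_\alpha=(\mathsf A_\alpha-i)^{-1}$, extended by zero on $W$. Every estimate below for $R_\alpha$ also holds for $R_\alpha^*$.

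**Lemma 4.3.** *Uniformly in $\alpha$, we have $\Pi R_\alpha=O(c)$ and $XR_\alpha=O(\ell c)$.*

*Proof.* Let $u=R_\alpha v$ with $\|v\|=1$. Then
$$(A+h\Pi)u=ch\,\mathsf A_\alpha u+w,$$
where $w\in W$ is tempered. The boxes are disjoint from the tube, so $Z^*w$ is negligible. Applying $Z^*$ and using (3.3), we get $Z^*u=O(c)$. Hence
$$Au=hf+w,\qquad f=O(c).$$

Fix a box and drop the index $i$. Let $a^+(t)$ be the vector of coefficients of $\mathcal F^*u(t,\cdot)$ along the $e_j$. Let $a^-(t)$ be the corresponding vector for $\overline{\mathcal F}$ and $\overline{e_j}$. Define $f^\pm$ in the same way. Up to negligible errors,
$$\pm D_ta^\pm=f^\pm+\chi^0\zeta_0\pm\chi^1\zeta_1,
\qquad
\int\chi^0(a^++a^-)\,dt=\int\chi^1(a^+-a^-)\,dt=0 ,$$
for some constant vectors $\zeta_0,\zeta_1$.

The term $\zeta_0$ cancels in the equation for $a^++a^-$, and $\zeta_1$ cancels in the equation for $a^+-a^-$. Integrate these two equations from the left and right ends respectively. On the interval between the bumps we obtain
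$$\|a^\pm\|_{L^2}\le C\ell\big(\|f^+\|+\|f^-\|\big)+O(h^\infty).$$

In the tube, the same equations hold without $\zeta_0$ and $\zeta_1$. By Lemma 3.1, the bound on $Z^*u$ gives $\int\psi a^\pm dt=O(c)$. Thus $\|a^\pm\|=O(c)$ there.

The boxes are microlocally disjoint, so the sum of all the $\|f^\pm\|^2$ is at most $C\|f\|^2$. Finally, $\|Xu\|^2$ is at most $C$ times the sum of the $\|a^\pm\|^2$ over the cores, plus a negligible term. ∎

### 4.2. Counting the remaining eigenvalues

Put $r=\mu/(c^2h)$. We write $[r]$ for any operator of rank at most $Cr$.

**Lemma 4.4.** *Suppose $\ell^2c$ is small enough, and let $E=\mathbf 1_{[-1,1]}(\mathsf A_0)$. Then:*

1. *$\operatorname{rank}E\le\dim W+Cr$;*
2. *each $\mathsf A_\alpha+3E$ has at most $Cr$ eigenvalues in $[-\frac12,\frac12]$;*
3. *$\alpha\mapsto\arctan(\mathsf A_\alpha+3E)$ is Lipschitz in norm, with constant $C/c$.*

*Proof.* Let $(a_j,v_j)$ be the eigenpairs of $A(\alpha)$, and let $g$ be a Schwartz function with $\hat g$ supported near $0$. The local Weyl law [DS] states that
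$$h\sum_jg\Big(\frac{a_j-a}h\Big)\|(1-X)v_j\|^2\longrightarrow(2\pi)^{-2}\int g\ \int_{\{p=a\}/\mathbb Z^2}(1-\sigma(X))^2,$$
uniformly in $\alpha$ and small $a$. Take $g\ge\mathbf 1_{[-1,1]}$, and sum over small $a\in h\mathbb Z$ with weights $(1+a^2/h^2)^{-1}$. Eigenvalues away from $0$ contribute $o(1/h)$ by Weyl's bound. Therefore
$$\|(1-X)(A/h-i)^{-1}\|_{HS}^2\le C\mu/h .$$
Separating the singular values larger than $c$, we find
$$(1-X)(A/h-i)^{-1}=O(c)+[r].\tag{4.2}$$

The operator $(A/h-i)R_0$ is $O(1)$ plus an operator with range in $W$. By (4.2) and Lemma 4.3, $R_0$ is thus $O(\ell c)$ plus an operator of rank at most $\dim W+Cr$. This proves (1).

For (2), fix $\chi\in C_c^\infty(\operatorname{int}F)$ equal to $1$ near $\overline O$. Fix also a smooth periodic $\chi'$ that vanishes on $O$ and equals $1$ near $\operatorname{supp}(1-\chi)$. The quadratic form gives $h\nabla R_\alpha=O(1)$. Since $\chi'W=0$, it follows that $(A/h-i)\chi'R_\alpha=O(1)$. Also $(A/h-i)\Pi=O(1)$.

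Insert $X+(1-X)$, and use (4.2), Lemma 4.3 and the fact that $X$ commutes with cutoffs up to $O(h)$. For all $\alpha,\alpha'$ we get
$$\chi'R_\alpha=O(\ell c)+[r],\qquad \Pi(\alpha')\chi R_\alpha=O(\ell c)+[r].\tag{4.3}$$
The same bound holds for $h^{-1}[A,\chi]R_\alpha$. Indeed, $h^{-1}[A,\chi](A+2)^{-1}=O(1)$, and $(A+2)\chi'R_\alpha=2\chi'R_\alpha+O(h)$.

Multiplication by $\chi$ preserves $W^\perp$ and maps the domain of $\mathsf A_\alpha$ into that of $\mathsf A_0$. Hence
$$R_\alpha-R_0=(1-\chi)R_\alpha-R_0(1-\chi)+c^{-1}R_0\Big(h^{-1}[A,\chi]+\Pi(0)\chi-\chi\Pi(\alpha)\Big)R_\alpha .$$
We have $[A,\chi]=\chi'[A,\chi]$ and $\Pi^2=\Pi+O(h^\infty)$. So each of the three products multiplied by $c^{-1}$ contains two factors of the form $O(\ell c)+[r]$. Consequently
$$R_\alpha-R_0=O(\ell^2c)+[r].$$

The resolvents $R'_\alpha=(\mathsf A_\alpha+3E-i)^{-1}$ satisfy the same estimate, because
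$$R'_\alpha-R'_0=(1-3R'_\alpha E)(R_\alpha-R_0)(1-3ER'_0).$$
Now $\|R'_0\|\le1/\sqrt2$, whereas each eigenvalue in $[-\frac12,\frac12]$ gives $R'_\alpha$ a singular value at least $2/\sqrt5$. This proves (2).

For (3), fix a smooth $\beta:\mathbb R^2\to\mathbb R^2$ with $\beta(x+m)=\beta(x)+m$ and $\beta=0$ on $O$. Conjugation by $e^{i\alpha\cdot\beta}$ fixes $W$. It turns $\mathsf A_\alpha+3E$ into a family $\mathsf D_\alpha$ with constant domain.

The trigonometric polynomial $\Pi(\alpha)$ has bounded norm and degree, and hence bounded derivatives. Therefore
$$\|(\partial_\alpha\mathsf D_\alpha)u\|\le\frac Cc\big(\|u\|+\|h\nabla u\|\big)\le\frac Cc\big(\|u\|+\|u\|^{1/2}\|\mathsf D_\alpha u\|^{1/2}\big).$$
It follows that $\|\partial_\alpha(\mathsf D_\alpha-is)^{-1}\|\le Cc^{-1}s^{-3/2}$ for $s\ge1$. Now use
$$\arctan x=\operatorname{Re}\int_1^\infty(x-is)^{-1}ds,$$
and undo the conjugation. ∎

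### 4.3. Proof of Proposition 4.1

We need a standard linearization device.

**Lemma 4.5.** *A tempered symmetric periodic matrix $B$ of size $n$ and range $R$ can be written as $-Y^*J^{-1}Y$. Here $Y$ and $J=J^*$ are nearest neighbor periodic matrices, $J$ has size at most $C_Rn$, and $Y,J,J^{-1}$ are tempered.*

*Proof.* Given $x$, introduce variables $y_m$, $|m|_\infty\le R$, that represent its translates. Impose $y_0=x$, and require each other $y_m$ to be the appropriate unit translate of $y_{m'}$, where $m'$ is a neighbor of $m$ closer to $0$.

These conditions read $Ly=Y_0x$, with $L$ nearest neighbor and block unitriangular. Under them, $\langle Bx,x\rangle=\langle B'y,y\rangle$ for a symmetric $B'$ of range zero. Take
$$J=\begin{pmatrix}B'&L^*\\L&0\end{pmatrix},\qquad Y=\begin{pmatrix}0\\Y_0\end{pmatrix}.\qquad∎$$

By Lemma 4.4 we may apply Lemma A.1 to $\mathsf A_\alpha+3E$. We obtain a space $\mathcal K\subset W^\perp$ and a trigonometric polynomial $P(\alpha)$ on $\mathcal K\oplus\mathbb C^m$ such that
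$$(\mathsf A_\alpha+3E)\oplus0+P(\alpha)\tag{4.4}$$
is uniformly invertible. The degree of $P$ is at most $C_c$, and $\dim\mathcal K+m\le C_cr$. Here $C_c$ depends on $c$ but not on $\mu$ or $h$.

Let $U_W,U_E,U_{\mathcal K}$ be given by real orthonormal bases of $W$, $\operatorname{Ran}E$ and $\mathcal K$. Let $\pi:\mathcal K\oplus\mathbb C^m\to\mathcal K$ be the projection, written in these coordinates. Put
$$U=(U_W,\ U_E,\ U_{\mathcal K},\ 0),\qquad
B=0\oplus\Big(-\frac1{3ch}\Big)\oplus\begin{pmatrix}0&-\pi\\-\pi^*&ch\,P\end{pmatrix}.$$

The first and third groups of variables are Lagrange multipliers. They impose $u\perp W$ and identify $U_{\mathcal K}^*u$ with the $\mathcal K$-part of the last variable. Eliminating the second group adds $3chE$. What remains is $ch$ times (4.4), so the inverse is tempered.

Finally, use Lemma 4.5 to replace $chP$ by a nearest neighbor Schur complement. The resulting bordered operator has size at most
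$$2\dim W+C'_c\,r\le\big(C/\ell+C'_c\,\mu/c^2\big)/h .$$
Choose $\ell$ with $C/\ell\le\nu/2$, then $c$ as in Lemma 4.4, and then $\mu$ small. ∎

## 5. From finite rank to a smooth coefficient: Proof of Theorem 1.3

### 5.1. Coupling two crossing rays

A potential oscillating at the intersection of two rays couples those rays and no others. The next lemma makes this precise.

**Lemma 5.1.** *Let $\mathcal C\subset\Sigma\times\Sigma$ be a compact set of pairs whose rays cross transversally, and let $\mathcal B_0\subset\mathbb R^2$ be a ball. There is a ball $\mathcal B_1$ with the following property. Suppose $K$ has a real symmetric kernel that is tempered in $L^2$, is supported in $\mathcal B_0^2$, and has wavefront set meeting $\Sigma\times\Sigma$ only in $\mathcal C$. Then*
$$V=K+A\Phi+\Phi^*A+O(h^\infty)$$
*for a real function $V\in C_c^\infty(\mathcal B_1)$ and a real tempered operator $\Phi:L^2\to H^2$ with kernel supported in $\mathcal B_1^2$. Moreover, $\|V\|_{C^q}=O(h^{-C-q})$ for all $q$.*

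*Proof.* Write $K\equiv K'$ if $K-K'=A\Phi_1+\Phi_2^*A+O(h^\infty)$, with $\Phi_i:L^2\to H^2$ tempered and compactly supported. It suffices to show that $K$ is equivalent to a multiplication operator, since we can then symmetrize and take real parts.

Elliptic parametrices in either variable remove the part of a kernel away from $\Sigma\times\Sigma$, including its high frequency part. The identity
$$1-e^{-itA/h}=A\,\frac ih\int_0^te^{-isA/h}ds$$
lets us transport a microlocalized kernel along the flow in either variable.

After a finite microlocal partition of unity, we may therefore assume that the kernel is $K_0(x,x')+K_0(x',x)$. Here $K_0$ is microlocalized as close as we wish to a point $(x_0,\xi_0;x_0,\xi_0')\in\Sigma\times\Sigma$ with $\xi_0\ne\pm\xi_0'$.

Use (3.1) in both variables, and let $\mathcal I$ denote integration in $(t,t')$. A kernel microlocalized in the product chart and annihilated by $\mathcal I$ has the form $hD_t\Phi_1+hD_{t'}\Phi_2$, with $\Phi_i$ microlocalized in the chart. Such a kernel is equivalent to zero.

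Let $\Xi$ be a microlocal cutoff in the chart, equal to the identity near the given point. Consider
$$v\longmapsto\mathcal I\,\Xi\big(v(x)\delta(x-x')\big).\tag{5.1}$$
This is a transversal composition of Fourier integral operators, because $\{x=x'\}$ is transversal to $\Sigma\times\Sigma$. Its canonical relation matches the pair of rays through $(x,\xi)$ and $(x,\xi')$ with the point $(x,\xi+\xi')$.

This relation is locally the graph of a diffeomorphism. Indeed, transversal rays determine their intersection point. Also, addition of two covectors on a circle is a local diffeomorphism when $\xi\neq\pm\xi'$. Thus (5.1) is elliptic, up to a power of $h$. We can find a tempered $v$, microlocalized near $(x_0,\xi_0+\xi_0')$, which (5.1) maps to $\mathcal IK_0$ up to a negligible error. Then $K_0\equiv\Xi(v\delta)$.

The sum $\xi+\xi'$ determines the unordered pair $\{\xi,\xi'\}$. Hence on $\Sigma\times\Sigma$ the kernel $v\delta$ agrees microlocally with $\Xi(v\delta)$ plus its transpose, and the remainder is equivalent to zero. All supports are controlled by finitely many transport times, which depend only on $\mathcal C$. ∎

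### 5.2. The perturbation

Fix a real graph symbol $T$ of size $N$. Take $\mathbb A$ from Proposition 4.1, of size $n_0\le\nu/h$, with $\nu$ to be specified below. Append $N$ zero columns to $U$, and put $U'=(1-\Pi)U$.

Split the quasimodes as $Z=(Z_a,Z_b)$, where $Z_a$ has $n_0+N$ columns per cell. Set
$$K_1=Z_aU'^*+U'Z_a^* .$$

The columns of $U'$ belonging to the cell $F$ consist of functions supported in $\overline F$ and of quasimodes whose supports meet $\overline F$. All rays through their wavefront sets therefore meet $Q$. By Proposition 2.3(2), Lemma 5.1 applies to the contribution of this cell. Summing over translates gives periodic $V_1$ and $\Phi_1$. Put
$$\mathcal E=\Phi_1^*A\Phi_1-\Phi_1^*V_1-V_1\Phi_1 .$$

Let $\delta=h^M$ and $\kappa=\delta^{1/8}$, where $M$ will be large. By Lemma 4.5, choose $Y$ and $J$ with
$$-Y^*J^{-1}Y=(B\oplus\kappa T)-h^{-1}U^*\Pi U-Z_a^*\mathcal EZ_a .\tag{5.2}$$

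We linearize the term $\kappa T$ separately, at a cost in size independent of $h$. The range of the other terms is bounded in terms of $\rho$ and $\mathcal T$ alone. Hence $J$ has size at most $C_1n_0+O(1)$, with $C_1$ independent of $\nu$. We fix $\nu<c_0/(2+2C_1)$. By (3.3), we can then pad $J$ with an identity block, and $Y$ with zeros, to match the size of $Z_b$.

Nearest neighbor translates of the rays of $\mathcal T$ also meet $Q$. So Lemma 5.1 applies to
$$K_2=Z_bJZ_b^*,\qquad K_3=Z_bYZ_a^*+Z_aY^*Z_b^*,$$
and gives $V_2,\Phi_2,V_3,\Phi_3$. The dependence on $\kappa$ is affine, so the exponents in all tempered bounds are independent of $M$. Define
$$V=\delta V_1+\delta^{3/2}V_2+\delta^{7/4}V_3,\qquad\tilde\rho=(1-hb-V)\rho ,$$
and combine the $K_i$ and $\Phi_i$ into $K$ and $\Phi$ with the same weights. For any given $q$, we have $\tilde\rho\to\rho$ in $C^q$ as $h\to0$, provided $M$ is large.

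### 5.3. An index formula

Fix $\varepsilon'\in(0,1)$ and $L>1+\max\|T(\alpha)\|$. Put $\lambda^\circ=h^{-2}$ and $s=h^{-2}\delta^2\kappa$. Let $\mathcal N(\alpha,z)$ be the number of Floquet eigenvalues of $H_{\tilde\rho}$ below $\lambda^\circ+sz$. We write $i_-$ for the number of negative eigenvalues.

**Lemma 5.2.** *For large $M$ and small $h$ there is an integer $n$ with the following property. If $|z|\le L$ and $\operatorname{dist}(z,\operatorname{spec}T(\alpha))\ge\varepsilon'$, then $\lambda^\circ+sz$ is not a Floquet eigenvalue at $\alpha$, and*
$$\mathcal N(\alpha,z)=n+i_-\big(T(\alpha)-z\big).$$

*Proof.* We work in the fiber over $\alpha$. By the min-max principle, $\mathcal N(\alpha,z)=i_-(G_z)$, where
$$G_z=A+V-\delta^2\kappa z\,\tilde\rho/\rho .$$
The operator $1-\Phi$ is invertible on $L^2$ and on the domain of $A$. Lemma 5.1 gives
$$(1-\Phi)^*G_z(1-\Phi)=A+K+\delta^2\mathcal E-\delta^2\kappa z\big(1+O(h)\big)+O(\delta^{5/2}h^{-C}).$$

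After a negligible change, $Z$ is an isometry. Decompose the space as $(\operatorname{Ran}Z)^\perp\oplus\operatorname{Ran}Z_a\oplus\operatorname{Ran}Z_b$. Multiply on both sides by $\operatorname{diag}(1,\delta^{-1},\delta^{-3/4})$. Since $AZ$ and $Z^*U'$ are negligible, we obtain
$$\begin{pmatrix}A&U'&0\\U'^*&Z_a^*\mathcal EZ_a-\kappa z(1+O(h))&Y^*\\0&Y&J\end{pmatrix}+O(\delta^{1/4}h^{-C}).$$

Take the Schur complement of the last block. By (5.2), this cancels the second order term $Z_a^*\mathcal EZ_a$. Then rescale the last $N$ variables of $Z_a$ by $\kappa^{-1/2}$. The result is
$$\mathbb A'(\alpha)\oplus\big(T(\alpha)-z+O(h)\big)+O(\delta^{1/16}h^{-C}),$$
where, with the zero columns of $U$ omitted,
$$\mathbb A'=\begin{pmatrix}A|_{(\operatorname{Ran}Z)^\perp}&U'\\U'^*&B-h^{-1}U^*\Pi U\end{pmatrix}.$$

Up to a negligible error, $\mathbb A'$ is the Schur complement in $\mathbb A$ of the block $h$ on $\operatorname{Ran}Z$. So it has a tempered inverse. For large $M$ the errors affect neither invertibility nor inertia. Thus $G_z$ is invertible, and Haynsworth's additivity of inertia gives
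$$i_-(G_z)=i_-\big(J(\alpha)\big)+i_-\big(\mathbb A'(\alpha)\big)+i_-\big(T(\alpha)-z\big).$$

The first two terms add up to $\mathcal N(\alpha,-L)$. This number is independent of $\alpha$, because the band functions are continuous and never equal $\lambda^\circ-sL$. ∎

### 5.4. Proofs of Theorem 1.3 and Corollary 1.5

Every closed interval of length $2N\varepsilon'$ contains a point at distance at least $\varepsilon'$ from $\operatorname{spec}T(\alpha)$. Take $2N\varepsilon'<\min(\varepsilon,1)$ and $L>1/\varepsilon$. Lemma 5.2 then shows that $\tilde\rho$ satisfies the inequalities of Definition 1.1 for $(T,\varepsilon)$ when $h$ is small. Note that $n\ge1$, since $\lambda_1(0)=0$.

Let $\mathcal G(T,\varepsilon)\subset\mathcal U$ be the set of coefficients that satisfy those inequalities for some $n,s,\lambda^\circ$. It is open, since each band function depends continuously on the coefficient, uniformly in $\alpha$. It is dense, since $\rho_*\in\mathcal U$ and the order $q$ were arbitrary.

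The universal coefficients in $\mathcal U$ form the intersection of these sets over rational $\varepsilon$ and symbols with rational coefficients. Baire's theorem completes the proof of Theorem 1.3.

For the corollary take $N=1$, so that $T$ is an arbitrary even real trigonometric polynomial. Any choice of $T$ gives isolated bands at arbitrarily high energy, which proves (1). For (2), take $T$ with all its minimizers in the given neighborhood. For (3), take $T$ with many strict local minima of different values. Both properties pass to functions uniformly close to $T$, in the form required. ∎

## 6. Examples: Proof of Theorem 1.4

Let $\rho_0$ be smooth, positive and periodic. Constants in this section depend only on $\rho_0$.

Given a small $\epsilon>0$, take the horizontal and vertical segments of a grid of mesh $\epsilon$ in $[-3,4]^2$. Join them by long arcs into one closed immersed curve $\gamma$ of Euclidean curvature at most $1$. After a $C^2$-small perturbation, its projection to the torus has finitely many multiple points, all of them transversal double points.

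Near each double point, replace both branches by geodesic arcs of $\rho_0$. To do so, write a branch as a graph $y=O(t^2)$ over its tangent geodesic and cut it off near $t=0$. This change is $C^1$-small. The geodesic curvature $k(t)$ now satisfies $|k|\le C$ and vanishes near the double points.

In Fermi coordinates along the remaining arcs put
$$u=\pm k(t)\,y\,\chi(y/\sigma),$$
where $\chi$ is a cutoff equal to $1$ near $0$, and extend $u$ periodically. With the appropriate sign, $\gamma$ is a ray of $e^{2u}\rho_0$. For small $\sigma$ we have $|u|\le C\sigma$ and $|\nabla u|\le C$, independently of $\epsilon$.

All rays of the new coefficient therefore have Euclidean curvature at most $C$. If $\epsilon$ is small, every ray through $Q$ is nearly straight over the length $10\epsilon$. It must then cross a segment of the perturbed grid transversally. This is Definition 1.2(2).

Finally, on an arc free of double points, subtract $\Lambda\phi(t)y^2\chi(y/\sigma')$ from $u$, where $\phi\ge0$ is a bump function. The curve $\gamma$ remains a ray, and the Gauss curvature along it increases by $2\Lambda\phi$. For large $\Lambda$ the arc contains conjugate points, which gives (3).

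The rotation number of the Jacobi equation is continuous in $\Lambda$ and tends to infinity. Choose a large $\Lambda$ at which it is irrational. Then $\gamma$ is elliptic, which gives (1). Taking $\sigma'$ small preserves the bounds on $u$ and $\nabla u$. Hence $e^{2u}\rho_0\in\mathcal U$, and it is as close to $\rho_0$ in the uniform norm as we wish. ∎

With $\rho_0=1$ we obtain open sets of smooth media of arbitrarily low contrast in which Corollary 1.5 holds generically.

## Appendix A. Removing a few eigenvalues

The following lemma is a quantitative real version of the construction of spectral sections by Melrose and Piazza [MP]. What matters is that $C$ does not depend on $r$.

**Lemma A.1.** *For each $\Lambda$ there is $C$ with the following property. Let $\mathsf D(\alpha)$, $\alpha\in\mathbb T^2$, be self-adjoint operators, bounded below and with compact resolvent, on a Hilbert space with a conjugation. Assume that:*

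- *$\mathsf D(-\alpha)=\overline{\mathsf D(\alpha)}$;*
- *$\arctan\mathsf D$ is $\Lambda$-Lipschitz in norm;*
- *each $\mathsf D(\alpha)$ has at most $r$ eigenvalues in $[-\frac12,\frac12]$.*

*Then there are a conjugation invariant subspace $\mathcal K$, an integer $m$, and a Hermitian trigonometric polynomial $P(\alpha)=\overline{P(-\alpha)}$ on $\mathcal K\oplus\mathbb C^m$ such that*
$$\dim\mathcal K+m\le Cr,\qquad\deg P\le C,\qquad\|P\|\le C,\qquad\big\|(\mathsf D\oplus0+P)^{-1}\big\|\le C .$$

*Proof.* We may take $r$ to be an integer. Divide $\mathbb T^2$ into squares of a small side $s$ with $\pi/s\in\mathbb N$. The fixed points of $\alpha\mapsto-\alpha$ are vertices, and all other cells are exchanged in pairs. We construct $P$ on one cell of each pair and use conjugation on the other.

Let $n_v=i_-(\mathsf D(v))$ and $n=\max n_v$, where $v$ runs over the vertices. By the min-max principle for $\arctan\mathsf D$, the numbers $n_v$ at adjacent vertices differ by at most $r$. Hence $n-n_v\le m_1:=2\pi r/s$. Put $m=m_1+(m_1+r)$, and call the last $m_1+r$ coordinates *spare*.

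For a cell $\sigma$ of dimension $j$ and center $\alpha_\sigma$, put
$$E_\sigma=\mathbf 1_{[-(j+1)/6,\,(j+1)/6]}\big(\mathsf D(\alpha_\sigma)\big)\oplus1_{\mathbb C^m}.$$
Let $\mathcal K\oplus\mathbb C^m$ be the sum of the ranges of these projections.

As $s\to0$, the oscillation of $(\mathsf D-i)^{-1}$ on a cell tends to zero. So does $\|(1-E_\sigma)E_{\sigma'}\|$ for $\sigma'\subset\partial\sigma$. Both facts follow from the continuous functional calculus, at rates depending only on $\Lambda$.

Call $P$ *$C_0$-admissible at $\alpha$* if $\|P\|\le C_0$, and $\mathsf D(\alpha)\oplus0+P$ has exactly $n$ negative eigenvalues and an inverse of norm at most $C_0$. By the resolvent identity, small changes of $P$ and $\alpha$ preserve this property with $2C_0$ in place of $C_0$. The permitted size of the changes depends only on $C_0$ and $\Lambda$. All admissibility constants below are absolute, so $s$ can be fixed in terms of $\Lambda$.

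*Vertices.* Put $P(v)=S_v-E_v(\mathsf D(v)\oplus0)$, where $S_v$ is the following Hermitian involution on $\operatorname{Ran}E_v$. It equals $\operatorname{sgn}\mathsf D(v)$ on the spectral subspace, with $\operatorname{sgn}0=1$. It equals $-1$ on the first $n-n_v$ coordinates of $\mathbb C^m$, and $+1$ on the others. This $P(v)$ is $6$-admissible, and it is real at the fixed points.

*Reduction on an edge or face $\sigma$.* Suppose $P$ is defined on $\partial\sigma$. On a collar, interpolate linearly from $P$ to the nearby operator $E_\sigma PE_\sigma$. The matrix
$$G=E_\sigma\big(\mathsf D(\alpha_\sigma)\oplus0+P\big)E_\sigma$$
on $\operatorname{Ran}E_\sigma$ has bounded norm, bounded inverse and constant signature along $\partial\sigma$. On a second collar, interpolate linearly from $G$ to $S=\operatorname{sgn}G$. It remains to extend the family of involutions $S$ over the rest of $\sigma$.

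*Edges.* The two involutions are conjugate by some $e^{iY}$ with $Y=Y^*$ and $\|Y\|\le\pi$. Use the path $e^{itY}$, leaving the spare coordinates untouched.

*Faces.* Here we have a loop $S_0(t)\oplus1$, $0\le t\le1$, with bounded Lipschitz constant. The involution $S_0$ acts in dimension at most $m_1+r$. Solving $u'=\frac12S_0'S_0u$ with $u(0)=1$ gives unitaries such that $S_0(t)=u(t)S_0(0)u(t)^*$.

Write $u(1)=e^{iY}$, with $\|Y\|\le\pi$ and $Y$ commuting with $S_0(0)$. Replacing $u(t)$ by $u(t)e^{-itY}$ makes $u$ a loop. Our family is then also obtained by conjugating with $u\oplus u^{-1}$, where $u^{-1}$ acts on spare coordinates. This loop is contracted to the identity by Whitehead's homotopy
$$(u\oplus1)\,R_\theta\,(1\oplus u^{-1})\,R_\theta^{-1},\qquad0\le\theta\le\pi/2,$$
where $R_\theta$ rotates the two summands into each other.

We have obtained an admissible family on $\mathbb T^2$, with the required symmetry and Lipschitz constant $O(1/s)$. A Fejér mean of this family, of degree depending only on $s$, is close enough to remain admissible. ∎
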